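\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,hmargin=1in,vmargin=1.2in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\DeclareMathOperator{\real}{Re}
\DeclareMathOperator{\imag}{Im}
\DeclareMathOperator{\supp}{supp}
\newcommand{\dbar}{\bar\partial}
\newcommand{\one}{\mathbf{1}}

\title{Sharp semiclassical resolvent bounds in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the optimal weighted resolvent bound for semiclassical Schr\"odinger operators in the plane whose potential is real, has a prescribed modulus of continuity, and is long range near infinity. The bound $e^{C/h}$, known for Lipschitz potentials, holds for all potentials with a given modulus if and only if the modulus satisfies Dini's condition. For potentials that are only bounded, the optimal bound is $\exp(Ch^{-1}\sqrt{\log h^{-1}}\,\log\log h^{-1})$. We also find the optimal radius beyond which the resolvent norm is $O(1/h)$.
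\end{abstract}
\maketitle

\section{Introduction}

Let $V\colon\mathbb R^2\to\mathbb R$ be bounded and measurable, and put
\begin{equation}\label{P}
P=P_h:=-h^2\Delta+V-E,\qquad E>0,\quad 0<h\le1.
\end{equation}
By a \emph{modulus} we mean a nondecreasing function $\omega\colon(0,\infty)\to(0,\infty)$, constant on $[1,\infty)$, such that $\omega(t)/t$ is nonincreasing. We say that $V$ has modulus $\omega$ if $|V(x)-V(y)|\le c\,\omega(|x-y|)$ for some $c$ and all $x\ne y$. We do not require $\omega(0+)=0$, so every bounded potential has the modulus $\omega\equiv1$. The size of the resolvent is governed by
\begin{equation}\label{kappa}
\kappa=\kappa(h):=\Big(2+\int_h^1\frac{\omega(t)}{t}\,dt\Big)^{1/2}.
\end{equation}
We write $r=|x|$, and $\one_{\ge R}$ for the indicator of $\{r\ge R\}$. Norms without subscript are those of $L^2(\mathbb R^2)$ or of operators on it.

\begin{theorem}\label{upper}
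Let $V$ have modulus $\omega$. Suppose that
\begin{equation}\label{infinity}
\limsup_{|x|\to\infty}V(x)<E,\qquad \partial_rV\le\nu(r)\quad\text{for large }r,
\end{equation}
the latter in the sense of distributions, where $\nu\ge0$ is integrable and $r\nu(r)\to0$ as $r\to\infty$. Given $s>1/2$, there exist $C,h_0>0$ such that, whenever $\varepsilon>0$ and $0<h\le h_0$,
\begin{equation}\label{bound1}
\big\|(1+|x|)^{-s}(P-i\varepsilon)^{-1}(1+|x|)^{-s}\big\|\le\exp\Big(\frac{C\kappa\log\kappa}{h}\Big),
\end{equation}
\begin{equation}\label{bound2}
\big\|(1+|x|)^{-s}\one_{\ge R}(P-i\varepsilon)^{-1}\one_{\ge R}(1+|x|)^{-s}\big\|\le\frac Ch,\qquad R=C\kappa.
\end{equation}
\end{theorem}

If $\omega$ satisfies Dini's condition $\int_0^1\omega(t)\,dt/t<\infty$, in particular if $V$ is H\"older continuous, then $\kappa$ is bounded. The right side of \eqref{bound1} is then $e^{C/h}$, and $R$ can be taken independent of $h$. If $\omega\equiv1$, in particular for any real $V\in L^\infty$ with compact support, the right side of \eqref{bound1} is
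\begin{equation}\label{bounded}
\exp\big(Ch^{-1}\sqrt{\log h^{-1}}\,\log\log h^{-1}\big).
\end{equation}
The bound $e^{C/h}$ is attained by smooth potential wells; see Datchev, Dyatlov and Zworski \cite{ddz}. For every modulus that fails Dini's condition, both the exponent in \eqref{bound1} and the radius in \eqref{bound2} are optimal as well.

\begin{theorem}\label{lower}
Let $E>0$, $s>1/2$, and let $\omega$ be a modulus with $\int_0^1\omega(t)\,dt/t=\infty$. There exist a real, compactly supported $V$ with modulus $\omega$, a constant $c>0$, and sequences $h_j\to0$, $\varepsilon_j>0$, such that
\begin{equation}\label{bound3}
\big\|(1+|x|)^{-s}\one_{\ge R}(P-i\varepsilon)^{-1}\one_{\ge R}(1+|x|)^{-s}\big\|\ge\exp\Big(\frac{c\kappa}{h}\log\frac\kappa R\Big)
\end{equation}
for $(h,\varepsilon)=(h_j,\varepsilon_j)$ and all $3\le R\le c\kappa$.
\end{theorem}

The potential in Theorem \ref{lower} does not depend on $h$. Thus Dini's condition is the exact threshold both for the bound $e^{C/h}$ and for the bound $C/h$ outside a fixed disc.

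Exponential resolvent bounds originate with Burq \cite{bu98,bu02}, for smooth coefficients; see also Cardoso and Vodev \cite{cavo}. For long range Lipschitz potentials, \eqref{bound1} and \eqref{bound2} are due to Datchev \cite{da} in dimensions at least three and to Shapiro \cite{sh19} in dimension two. The theorem of \cite{sh19} is contained in the case $\omega(t)=\min(t,1)$ of Theorem \ref{upper}. Galkowski and Shapiro \cite{gs1} relaxed the decay to a condition of the type \eqref{infinity}.

Below Lipschitz regularity, the known bounds lose a power of $h$ in the exponent. Klopp and Vogel \cite{kv} and Shapiro \cite{sh20} proved the bound $\exp(Ch^{-4/3}\log h^{-1})$ for bounded, compactly supported $V$. Vodev \cite{vo} obtained $\exp(Ch^{-4/(3+\alpha)}\log h^{-1})$ for $\alpha$-H\"older potentials; see also \cite{gs2}, and \cite{ca1} for general moduli on closed surfaces. The loss was known to be absent on the line \cite{ds} and for compactly supported radial potentials \cite{dgs}. Some of these papers allow rough tails at infinity, or assume regularity only in the radial variable. We do not treat rough tails: \eqref{infinity} is imposed outside some disc.

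That real potentials in the plane are special is known from work on the Landis conjecture. Logunov, Malinnikova, Nadirashvili and Nazarov \cite{lmnn} proved quantitative unique continuation for $\Delta u=Wu$, with $W$ real and $|W|\le M$, at the rate $\sqrt{M\log M}$. Ervedoza and Le Balc'h \cite{el} allowed a source term, and Campagne \cite{ca2} gave versions for semiclassical eigenfunctions. Kukavica and Xu \cite{kx} recently showed that the rate is sharp. For $\omega\equiv1$, our interior estimate (Lemma \ref{interior}) is essentially known from \cite{lmnn,el}, and only its proof is new. Those results gain nothing from continuity of the potential.

The usual Carleman estimates treat the rough part of $V$ as an error, so they apply equally to complex potentials, for which Meshkov \cite{me} showed that the exponent $4/3$ occurs. We use a Carleman estimate only near infinity. In the interior we use the maximum modulus principle. To a real function $u$ we attach a complex amplitude $U=\partial u-\bar bu$ and a weight $\Phi$ such that $Ue^{-\Phi}$ is holomorphic near every point where its modulus is largest. This is a variant of the Bers--Vekua similarity principle, which Kenig, Silvestre and Wang \cite{ksw} applied to potentials of one sign. Here $\Phi$ solves a perturbed eikonal equation that depends on $u$, and the integral in \eqref{kappa} controls its gradient. Sections \ref{s:weight}--\ref{s:upper} carry this out.

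The examples occupy Sections \ref{s:examples} and \ref{s:lower}. As in \cite{kx}, we start from a meromorphic function and remove its poles; Lemmas \ref{correction} and \ref{pole} are the construction of \cite{kx} with one more derivative estimated. The new step is to put the poles on a Cantor set and to lower the frequency near it, scale by scale, with a potential of modulus $\omega$. The factor $\log\kappa$ comes from tunneling through the centrifugal barrier at angular momentum $\kappa/h$.

\section{Construction of the weight function}\label{s:weight}

Identify $\mathbb R^2$ with $\mathbb C$, so that $\Delta=4\partial\dbar$. In this section and the next, $\lesssim$ hides an absolute constant. Let $Tf=(\pi z)^{-1}*f$ and $S=\partial T$ be the Cauchy and Beurling transforms. For compactly supported $f\in L^4$ one has $Tf\in W^{1,4}_{\rm loc}$, $\dbar Tf=f$ and $\|Sf\|_{L^4}\lesssim\|f\|_{L^4}$. The kernel of $S$ is $-1/\pi z^2$, and $S$ maps the indicator of a disc to a function vanishing on that disc \cite[Chapter 4]{aim}.

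Fix an integer $J\ge1$ and put $B=B(0,2^J)$. Fix $0\le\rho\in C_0^\infty(B(0,1))$ with integral one. Define
\[
\Omega_j(f):=\sup_z\inf_{\alpha\in\mathbb C}\Big(\frac1{\pi4^j}\int_{B(z,2^j)}|f-\alpha|^4\Big)^{1/4},\qquad
\|f\|_*:=\sum_{j\ge0}\Omega_j(f)+J\sup_{j\ge0}\frac{\Omega_j(f)}{1+j}.
\]
The following mean oscillation estimates are of a classical type; compare \cite{pe}.

\begin{lemma}\label{osc}
For $f\in L^4(\mathbb C)$,
\[
\|\rho*f\|_{L^\infty}+\|\rho*f\|_*\lesssim\|f\|_*,\qquad
\|\nabla\rho*f\|_{L^\infty}+\sup_z\|f-\rho*f\|_{L^4(B(z,1))}\lesssim J^{-1}\|f\|_*.
\]
If $f$ has compact support, then $\|Sf\|_*\lesssim\|f\|_*$. If $f=0$ outside $B$, then $\|f\|_*\lesssim J\|f\|_{L^\infty}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{osc}]
Fix $z$, and let $f_i$ be the mean of $f$ on $B_i=B(z,2^i)$. We have $|\rho*f(z)-f_0|\lesssim\Omega_0(f)$, $|f_{i+1}-f_i|\lesssim\Omega_{i+1}(f)$ and $f_i\to0$. This bounds $\rho*f$. Minkowski's inequality gives $\Omega_j(\rho*f)\lesssim\Omega_j(f)$. Both terms in the second estimate are $\lesssim\Omega_1(f)$.

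For given $j$, write
\[
f=(f-f_{j+1})\one_{B_{j+1}}+\sum_{i>j+1}(f-f_i)\one_{B_i\setminus B_{i-1}}+\sum_{i>j+1}(f_{i-1}-f_i)\one_{B_{i-1}},
\]
apply $S$, and restrict to $B_j$. The last sum contributes nothing. The first term is handled by the $L^4$ bound. The transform of the $i$th term of the middle sum has gradient $\lesssim2^{-i}\Omega_i(f)$. Hence $\Omega_j(Sf)\lesssim\sum_{i>j}2^{j-i}\Omega_i(f)$, which gives $\|Sf\|_*\lesssim\|f\|_*$. Finally, if $f=0$ outside $B$, then
\begin{equation}\label{tail}
\Omega_j(f)\le\min(1,2^{(J-j)/2})\|f\|_{L^\infty},
\end{equation}
and the last assertion follows.
\end{proof}

Let $\delta>0$ be a small absolute constant and set $\eta:=\delta/J$. Let $q$ be a real measurable function, vanishing outside $B$, such that
\begin{equation}\label{qsmall}
\sum_{j=0}^Jo_j\le\delta^2,\qquad o_j:=\sup_{|z-z'|\le2^j}|q(z)-q(z')|.
\end{equation}
Then $|q|\le o_J\le\delta^2$. Since $o_j$ is nondecreasing, $o_j\le\delta^2/(J-j+1)\le(1+j)\delta^2/J$ for $j\le J$. Using also \eqref{tail}, we see that $q_0:=\rho*q$ satisfies
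\begin{equation}\label{q0}
|q_0|\le\delta^2,\qquad\|q_0\|_*\lesssim\delta^2,\qquad|q-q_0|+|\nabla q_0|\lesssim\delta\eta.
\end{equation}

Let $u\in W^{2,4}$ be real and supported in $B$, with $g:=\partial\dbar u-qu\in L^\infty$. To a smooth function $a$ with $|a-1|\le1/2$ we associate
\[
b:=\frac{q_0}a,\qquad U:=\partial u-\bar bu,\qquad D:=u-\frac Ua-\frac{\dbar u}{\bar a},\qquad X:=q_0D+(q-q_0-\dbar\bar b)u+g.
\]
Note that $D=(1+q_0|a|^{-2})u-2\real(\partial u/a)$ is real. Differentiation gives
\begin{equation}\label{identities}
\dbar U=bU+X,\qquad
\partial D=U-\frac{\partial U}a-\frac{(q-q_0)u+g}{\bar a}+\frac{U\,\partial a}{a^2}+\frac{\dbar u\,\partial\bar a}{\bar a^2}.
\end{equation}
The model is the plane wave $u=\real e^{az+b\bar z}$ with constant $a$ and $q$. There $U$ is a multiple of $e^{az+b\bar z}$ and $D=0$.

\begin{lemma}\label{weight}
If $\delta$ is small enough, then for every $\theta>0$ there is $\Phi\in W^{1,4}_{\rm loc}(\mathbb C)$ with the following properties, where $a=\rho*\partial\Phi$ and $\psi=\real\Phi$.
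\begin{enumerate}
\item[(i)] $|a-1|\le1/2$, $|\nabla a|\lesssim\eta$, $|\nabla b|\lesssim\delta\eta$, and $\|\partial\Phi-a\|_{L^4(B(z,1))}\lesssim\eta$ for all $z$.
\item[(ii)] $\dbar\Phi=b+Y$, where $|Y|\le\eta$, and $Y=X/U$ wherever $|U|\ge\theta$ and $|X|\le\eta|U|$.
\item[(iii)] $|\psi(z)-\psi(z')|\lesssim1+|z-z'|$, and $e^{\psi(z-t)}\lesssim e^{-t/2}e^{\psi(z)}$ for $t\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{weight}]
For a constant $A$ to be chosen, let $\mathcal K$ be the set of $m\in L^4$ that vanish outside $2B$ and satisfy $\|m\|_*\le A\delta$. It is closed and convex. It is bounded, because $\Omega_{J+2}(m)$ controls $\|m\|_{L^4}$ up to a factor depending on $J$.

For $m\in\mathcal K$ put $a=1+\rho*Sm$. By Lemma \ref{osc}, $|a-1|+\|a\|_*\lesssim A\delta$, and we make this at most $1/2$. Then $\Omega_j(b)\lesssim\Omega_j(q_0)+\delta^2\Omega_j(a)$, so $\|b\|_*\lesssim\delta^2$. Define
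\[
Y:=\frac{X\bar U}{\max(|U|^2,\ \eta^{-2}|X|^2,\ \theta^2)}.
\]
This function vanishes outside $B$ and has the two properties stated in (ii). In particular $\|Y\|_*\lesssim J\eta=\delta$. If we take first $A$ large and then $\delta$ small, the map $m\mapsto b+Y$ sends $\mathcal K$ to itself. It is continuous and compact, since $m\mapsto a$ is continuous and compact from $\mathcal K$ to $C^1(\overline{2B})$, and $a\mapsto b+Y$ is continuous from there to $L^\infty$. Schauder's theorem provides a fixed point $m$.

Put $\Phi=z+Tm$. Then $\partial\Phi=1+Sm$ and $\dbar\Phi=m=b+Y$. Lemma \ref{osc} and \eqref{q0} give (i). The function $\rho*\Phi$ has bounded gradient, and its derivative in the real direction is $a+\rho*m=1+O(\delta)$. Morrey's inequality gives $|\Phi-\rho*\Phi|\lesssim1$. This proves (iii).
\end{proof}

\section{Proof of the interior estimate}\label{s:interior}

Around a maximum of its modulus, the whole gradient of a function is controlled by its $\dbar$ derivative.

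\begin{lemma}\label{bc}
If $\gamma\in W^{1,4}(B(z_0,2L))$ and $|\gamma|\le|\gamma(z_0)|$, then
$\|\nabla\gamma\|_{L^4(B(z_0,L))}\lesssim\|\dbar\gamma\|_{L^4(B(z_0,2L))}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{bc}]
We may assume $z_0=0$, $L=1$ and $\gamma(0)\ge0$. Let $\sigma$ be the norm on the right, and let $\gamma_1=T(\one_{B(0,2)}\dbar\gamma)$. Then $\|\gamma_1\|_{L^\infty}+\|\nabla\gamma_1\|_{L^4}\lesssim\sigma$. The function $\gamma_2=\gamma-\gamma_1$ is holomorphic on $B(0,2)$, and $\real(\gamma_2-\gamma_2(0))\le2\|\gamma_1\|_{L^\infty}$. The Borel--Carath\'eodory inequality gives $|\gamma_2'|\lesssim\sigma$ on $B(0,1)$.
\end{proof}

\begin{lemma}\label{sup}
There are absolute constants $\delta,C_1>0$ such that, if $q$ is as in \eqref{qsmall}, then
\[
\|u\|_{L^\infty}\le e^{C_12^J}\|\partial\dbar u-qu\|_{L^\infty}
\]
for all real $u\in W^{2,4}$ supported in $B$.
\end{lemma}

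\begin{proof}[Proof of Lemma \ref{sup}]
Suppose that $\|u\|_{L^\infty}=1$ and $\|g\|_{L^\infty}\le\theta:=e^{-C_12^J}$. Take $\Phi$ from Lemma \ref{weight} and put $\gamma=Ue^{-\Phi}$. This function lies in $W^{1,4}$, is continuous, and is supported in $B$.

Let $M_0=\max|\gamma|$ and $M_1=\max|u|e^{-\psi}$. Since $u$ is real, $|\nabla u|=2|\partial u|\lesssim(M_0+\delta^2M_1)e^\psi$. Integrating along horizontal lines from $-\infty$ and using (iii), we get $M_1\lesssim M_0+\delta^2M_1$. So $M_1\lesssim M_0$, and in particular $M_0>0$. Add a constant to $\Phi$ to make $M_0=1$. Then
\[
|u|+|\nabla u|\lesssim e^\psi.
\]
Because $\|u\|_{L^\infty}=1$, (iii) shows that $e^\psi\ge e^{-C2^J}$ on $B$, with $C$ absolute. Once $\delta$ is fixed, we can therefore choose $C_1$ so that $\theta\le\delta\eta e^\psi$ on $B$.

Put $\beta=|D|e^{-\psi}$ and $H=|\partial\gamma|+|\partial\Phi-a|+\eta$. We have
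\[
\dbar\gamma=e^{-\Phi}(X-YU),\qquad\partial U-aU=e^\Phi\big(\partial\gamma+(\partial\Phi-a)\gamma\big).
\]
From \eqref{q0}, \eqref{identities}, Lemma \ref{weight}, and the fact that $D$ is real, we obtain
\begin{equation}\label{three}
|X|\lesssim(\delta^2\beta+\delta\eta)e^\psi,\qquad|\dbar\gamma|\lesssim\delta^2\beta+\eta,\qquad|\nabla D|\lesssim He^\psi.
\end{equation}

Let $z_0$ be any point with $|\gamma(z_0)|=1$, and define
\[
[f]:=\sup_{L\ge1}L^{-1}\|f\|_{L^4(B(z_0,L))}.
\]
Then $[\beta]<\infty$, and $[f(\cdot-t)]\le(1+t)[f]$ for $t\ge0$. Lemma \ref{bc}, (i), and the second inequality in \eqref{three} give
\[
[H]\lesssim[\dbar\gamma]+\eta\lesssim\delta^2[\beta]+\eta.
\]
Integrating the third inequality along horizontal lines gives $\beta(z)\lesssim\int_0^\infty e^{-t/2}H(z-t)\,dt$ almost everywhere. Hence $[\beta]\lesssim[H]$. For small $\delta$ we conclude that $[\beta]+[H]\lesssim\eta$.

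By Morrey's inequality applied to $D$, it follows that $\beta\lesssim\eta$ on $B(z_0,1)$. So $|X|\lesssim\delta\eta e^\psi$ almost everywhere on this disc. Near $z_0$ we have $|U|\ge e^\psi/2$. For small $\delta$, this gives $|U|\ge\theta$ and $|X|\le\eta|U|$ there. By (ii), $\dbar\gamma=0$ near $z_0$, and the maximum modulus principle shows that $|\gamma|=1$ near $z_0$. Thus the nonempty compact set $\{|\gamma|=1\}$ is open in $\mathbb C$, which is impossible.
\end{proof}

\begin{lemma}\label{interior}
Let $V$ have modulus $\omega$, and let $r_1>0$. There is $C>0$ such that
\[
\|v\|\le e^{C\kappa/h}\|Pv\|
\]
for all $h\in(0,1]$ and all $v\in H^2$ supported in $B(0,r_1)$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{interior}]
Since $P$ is real, we may assume that $v$ is real. Let $\chi\in C_0^\infty(B(0,r_1+1))$ be real and equal to one on $B(0,r_1)$. For $A\ge1$ put $\ell=h/A\kappa$, and let $J$ be the least integer with $2^J\ell\ge r_1+2$. Set
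\[
u(z)=v(\ell z),\qquad q(z)=\frac{(\chi(V-E))(\ell z)}{4A^2\kappa^2},\qquad g=\partial\dbar u-qu.
\]
Then $(Pv)(\ell z)=-4A^2\kappa^2g(z)$. The function $\chi(V-E)$ has modulus $\omega$, so
\[
\sum_{j=0}^Jo_j\le\frac C{A^2\kappa^2}\Big(1+\int_\ell^1\frac{\omega(t)}t\,dt\Big)\le C\,\frac{\kappa^2+\log(A\kappa)}{A^2\kappa^2}.
\]
Fix $A$, independently of $h$, so that \eqref{qsmall} holds. Then $2^J\le C\kappa/h$.

Cut off the fundamental solution $\frac2\pi\log|z|$ to obtain a real $G\in L^2$, supported in $B(0,1)$, such that $\partial\dbar G$ is the Dirac mass plus some $G_1\in C_0^\infty$. Put $u_1=G*g$. Then
\[
(\partial\dbar-q)(u-u_1)=qu_1-G_1*g,
\]
and both $u_1$ and the right side are bounded by $C\|g\|$. The function $u-u_1$ is supported in $B$ and has bounded Laplacian, so it lies in $W^{2,4}$. Lemma \ref{sup} gives $\|u\|_{L^\infty}\le Ce^{C_12^J}\|g\|$, and the claim follows.
\end{proof}

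\section{Proof of Theorem \ref{upper}}\label{s:upper}

We may assume $s<1$ and $\varepsilon\le1$. After enlarging $\nu$, we may fix $e_0>0$ and $r_0\ge1$ such that
\[
E-V\ge4e_0,\qquad\partial_rV\le\nu,\qquad r^{-2s}\le\nu\le2e_0/r\qquad\text{for }r>r_0.
\]
Put $\tau=K_1\kappa$ and $L=K_2\tau$, where $K_1\ge1$ and $K_2\ge14r_0$ are constants chosen below. Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ on $[0,1/2]$, and $\chi=0$ near $[1,\infty)$. Define
\[
\varphi(r):=-\tau\int_r^\infty\chi(t/L)\,\frac{dt}t,\qquad
w(r):=\begin{cases}r^2/L^2,&r\le L,\\ \exp\big(e_0^{-1}\int_L^r\nu\big),&r>L.\end{cases}
\]
For $r>r_0$ we have $w\le C$, $0<w'\le2w/r$ and $w\nu\le e_0w'$. The next lemma is proved with the energy functional of \cite{cavo,da,sh19}.

\begin{lemma}\label{carleman}
If $K_2$ is large enough, there is $C>0$ such that, for all $v\in C_0^\infty(\{r>r_0\})$,
\begin{equation}\label{carl}
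\|(w')^{\frac12}e^{\varphi/h}v\|^2\le\frac C{h^2}\|(w')^{-\frac12}e^{\varphi/h}(P-i\varepsilon)v\|^2+\frac{C\varepsilon}h\big(\|v\|^2+\|h\nabla v\|^2\big).
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{carleman}]
Conjugating $P-i\varepsilon$ by $e^{\varphi/h}r^{1/2}$ gives
\[
P_\varphi=-h^2\partial_r^2+2h\varphi'\partial_r+\Lambda+V_\varphi-E-i\varepsilon,\qquad V_\varphi=V-(\varphi')^2+h\varphi''-\frac{h^2}{4r^2},
\]
where $\Lambda=-h^2r^{-2}\Delta_{\mathbb S^1}\ge0$. Primes denote $\partial_r$. We claim that, as distributions on $r>r_0$,
\begin{equation}\label{positive}
(w(E-V_\varphi))'\ge e_0w'.
\end{equation}
First, $(w(E-V))'\ge3e_0w'$. Next, the derivative of $w((\varphi')^2-h\varphi'')$ is supported in $[L/2,L]$ and is $O(\tau^2L^{-3})$. There $w'\ge1/L$, so this derivative is at least $-e_0w'$ if $K_2$ is large. Finally, $(h^2w/4r^2)'$ vanishes for $r<L$, and is at least $-w/r^3\ge-e_0w'$ for $r>L$. This proves \eqref{positive}.

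Let $u=e^{\varphi/h}r^{1/2}v$ and $F(r)=\|hu'\|_S^2-\langle(\Lambda+V_\varphi-E)u,u\rangle_S$, where the subscript refers to $L^2(\mathbb S^1)$. Then
\[\begin{split}
(wF)'={}&-2w\real\langle P_\varphi u,u'\rangle_S+(4h^{-1}w\varphi'+w')\|hu'\|_S^2+2\varepsilon w\imag\langle u,u'\rangle_S\\
&+(2w/r-w')\langle\Lambda u,u\rangle_S+\langle(w(E-V_\varphi))'u,u\rangle_S\\
\ge{}&-\frac{w^2}{h^2w'}\|P_\varphi u\|_S^2-2\varepsilon w\|u\|_S\|u'\|_S+e_0w'\|u\|_S^2.
\end{split}\]
The left side has integral zero. Since $e^{\varphi/h}\le\min(1,2r/L)$, we have $\varphi'e^{\varphi/h}\le2/K_2$. Hence $|u|+|hu'|\le Cr^{1/2}(|v|+|h\nabla v|)$, and \eqref{carl} follows.
\end{proof}

The estimate extends to every $v\in H^2$ supported in $\{r>r_0\}$ for which $(P-i\varepsilon)v$ has compact support. To see this, mollify $\chi(r/n)v$ and let $n\to\infty$. The commutator contributes $O(n^{s-1})\|v\|_{H^1}$, because $(w')^{-1/2}\le Cr^s$ for $r>L$.

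\begin{proof}[Proof of Theorem \ref{upper}]
Let $f\in L^2$ have compact support, and put $v=(P-i\varepsilon)^{-1}f$. The real and imaginary parts of $\langle f,v\rangle$ give
\begin{equation}\label{flux}
\varepsilon\big(\|v\|^2+\|h\nabla v\|^2\big)\le C|\langle f,v\rangle|.
\end{equation}
For a fixed cutoff $\chi_1$, Caccioppoli's inequality bounds $\|[P,\chi_1]v\|$ by the norms of $v$ and $f$ on any fixed neighborhood of $\supp\nabla\chi_1$.

Let $m=w'$ for $r>r_0$ and $m=L^{-2}$ otherwise. Then $cL^{-2}(1+r)^{-2s}\le m\le C$ everywhere, and $m\ge cr^{-2s}$ for $r>L$. Set
\[
I=\|m^{1/2}e^{\varphi/h}\one_{\ge2r_0}v\|,\qquad I_0=e^{\varphi(2r_0)/h}\|v\|_{L^2(r<3r_0)}.
\]
Cut $v$ off between $5r_0$ and $6r_0$ and apply Lemma \ref{interior}. With $C_0$ independent of $K_1$, this gives
\[
\|v\|_{L^2(r<3r_0)}\le e^{C_0\kappa/h}\big(\|f\|+\varepsilon\|v\|+\|v\|_{L^2(4r_0<r<7r_0)}\big).
\]
Now $\varphi(2r_0)=\varphi(4r_0)-\tau\log2\le-\tau\log2$. Choosing $K_1=(C_0+1)/\log2$, we find
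\begin{equation}\label{I0}
I_0\le e^{-\kappa/h}\big(\|f\|+\varepsilon\|v\|+LI\big).
\end{equation}
Next apply \eqref{carl} to $(1-\chi_1)v$, where $\chi_1\in C_0^\infty(B(0,2r_0))$ equals one near $\{r\le r_0\}$. With \eqref{flux}, this gives
\begin{equation}\label{I}
I\le\frac Ch\|m^{-1/2}f\|+\frac{CL}h\big(I_0+e^{-\kappa/h}\|f\|\big)+Ch^{-1/2}|\langle f,v\rangle|^{1/2}.
\end{equation}
Since $h^{-1}L^2e^{-\kappa/h}\to0$ as $h\to0$, \eqref{flux}--\eqref{I} imply, for small $h$,
\begin{equation}\label{global}
I^2+I_0^2\le\frac C{h^2}\|m^{-1/2}f\|^2+\frac Ch|\langle f,v\rangle|.
\end{equation}

If $f$ is supported in $\{r\ge L\}$, where $\varphi=0$, then $|\langle f,v\rangle|\le\|m^{-1/2}f\|\,I$. Hence $I\le Ch^{-1}\|m^{-1/2}f\|$, which gives \eqref{bound2} for every $R\ge L=K_1K_2\kappa$.

For general $f$, we use $-\varphi(2r_0)\le\tau\log L$ to get $\|m^{1/2}v\|\le CL^{\tau/h}(I+I_0)$. Then \eqref{global} gives $\|m^{1/2}v\|\le Ch^{-1}L^{2\tau/h}\|m^{-1/2}f\|$. As $\tau\log L\le C\kappa\log\kappa$, this proves \eqref{bound1}.
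\end{proof}

\section{Construction of the examples}\label{s:examples}

Notation in this section is independent of the previous three. In the first two lemmas, which are adapted from \cite[Section 3]{kx}, the constants in the conclusions depend only on those in the hypotheses. The first lemma turns an approximate real solution into an exact one.

\begin{lemma}\label{correction}
On an open subset of $\mathbb C$, let $e^\Phi$ be smooth and nonvanishing, let $W_0$ be smooth and real, and put $\mathcal E=e^{-\Phi}\Delta e^\Phi-W_0$. Suppose that, for a positive function $\Lambda$ and a constant $\sigma\lesssim\Lambda^2$,
\[
|\partial\Phi|-|\dbar\Phi|\gtrsim\Lambda,\qquad|\nabla^{j+1}\Phi|\lesssim\Lambda^{j+1},\qquad|\nabla^j\mathcal E|\lesssim\sigma\Lambda^j,\qquad0\le j\le3.
\]
Then there are smooth real $v,W_1$ with $\Delta v=(W_0+W_1)v$, $|W_1|\lesssim\sigma$ and $|\nabla W_1|\lesssim\sigma\Lambda$. Outside $\supp\mathcal E$, $v=\real e^\Phi$ and $W_1=0$.
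\end{lemma}

\begin{proof}[Proof of Lemma \ref{correction}]
Let $u=\real e^\Phi$, so that $|\nabla u|\gtrsim\Lambda|e^\Phi|$. Put $g=|\nabla u|^{-2}\real(\mathcal Ee^\Phi)$, $G=-ug/2$ and $v=e^Gu$. Since $\Delta u=W_0u+g|\nabla u|^2$, the equation holds with
\[
W_1=\Delta G+|\nabla G|^2-\nabla g\cdot\nabla u.
\]
For $j\le3$, Leibniz's rule gives $|\nabla^jg|\lesssim\sigma\Lambda^{j-2}|e^{-\Phi}|$ and $|\nabla^jG|\lesssim\sigma\Lambda^{j-2}$. The bounds follow.
\end{proof}

\begin{lemma}\label{pole}
Let $n$ be large and $n^{0.95}\le\alpha\le n$. Let $G$ be holomorphic on $|z|<n^{-0.7}$, with $|G'|\lesssim\min(n,\alpha\sqrt{\log n})$. On this disc there are smooth real $v,W$ with $\Delta v=Wv$, $|W|\lesssim\alpha^2$ and $|\nabla W|\lesssim\alpha^2n$. For $|z|\ge n^{-0.9}$, $v=\real(e^G/z)$ and $W=0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{pole}]
Put $\lambda_1=G'(0)$, $\lambda_0=\lambda_1/\max(1,|\lambda_1|/\alpha)$ and $G_1=G-\lambda_1z$. On $|z|\le2n^{-0.9}$, Cauchy's estimates give $|G_1^{(j)}|\lesssim n^{0.85j}=o(\alpha^j)$ for $j\ge1$. Using a cutoff in $\log r$, choose $\lambda(r)$ on the segment $[\lambda_0,\lambda_1]$, equal to $\lambda_0$ for $r\le5/\alpha$ and to $\lambda_1$ for $r\ge n^{-0.9}$, such that
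\[
|(r\partial_r)^j\lambda|\lesssim|\lambda_1|/\log n=o(\alpha),\qquad j\ge1.
\]
Let $\Phi=z\lambda(|z|)+G_1-\log z$. If $\lambda_0=\lambda_1$, then $\real e^\Phi$ is harmonic for $z\ne0$. Otherwise put $\Lambda=|\lambda(|z|)|\ge\alpha$. On $4/\alpha<|z|<2n^{-0.9}$ we have $|\partial\Phi|\ge\Lambda/2$, $|\nabla^{j+1}\Phi|\lesssim\Lambda^{j+1}$ and $|\nabla^j\dbar\Phi|\lesssim\Lambda^j|\lambda_1|/\log n$. Since
\[
e^{-\Phi}\Delta e^\Phi=4\partial\Phi\,\dbar\Phi+4\partial\dbar\Phi,\qquad\Lambda|\lambda_1|/\log n\lesssim\alpha^2,
\]
Lemma \ref{correction} applies on this annulus with $W_0=0$ and $\sigma=\alpha^2$.

It remains to remove the pole. On $|z|\le1/\alpha$ the function $\zeta=\alpha|e^{G(0)}|e^{-\Phi}$ is holomorphic, $|\zeta^{(j)}|\lesssim\alpha^j$, and $|\zeta|>1/4$ on the boundary. Moreover $\real e^\Phi$ is a constant multiple of $|\zeta|^{-2}\real\zeta$. Replace $|\zeta|^{-2}$ by $y(|\zeta|)$, where $y$ is smooth, positive, constant near zero, and equal to $t^{-2}$ for $t\ge1/4$. The resulting function solves $\Delta v=Wv$ with $W=|\zeta'|^2\,(y''+3y'/t)/y$, evaluated at $t=|\zeta|$. This $W$ obeys the required bounds.
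\end{proof}

Lemma \ref{pole} uses a small potential only if the frequency $|G'|$ at the pole is low enough. The next lemma lowers the frequency over many scales. We work on the cylinder $\mathcal C=\mathbb C/2\pi i\mathbb Z$.

\begin{lemma}\label{cylinder}
There are absolute constants $M,C_2>1$ and $\sigma_0\in(0,1)$, with $M^{3/2}$ an even integer, such that the following holds for all large $N$. Put $n=M^{3N/2}$. Let $a_1,\dots,a_N>0$, set $T_i=Na_N+\sum_{i\le j<N}a_j$, and suppose that
\begin{equation}\label{slow}
T_1=1,\qquad a_i\le\sigma_0T_{i+1}\quad(1\le i<N).
\end{equation}
Then there are smooth real $v,W$ on $\mathcal C$ with $\Delta v=n^2Wv$ and the following properties.
\begin{enumerate}
\item[(i)] $W$ is a sum of smooth functions supported in $|\real z|\le C_2$, at most two of which are nonzero at any point. For each of them there is $i\le N$ such that it is bounded by $C_2a_i$ and its gradient by $C_2a_iM^{2i}$.
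\item[(ii)] On $\pm\real z>C_2$ we have $v=\real\exp\big(n(\mp z/2+g_\pm(z))\big)$, where $g_\pm$ is holomorphic, $2\pi i$-periodic, and $|g_\pm|\le C_2$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{cylinder}]
Let $M=K^4$, with $K$ a large even integer, and put $\ell_i=M^{-i}$. Thus $\ell_N=n^{-2/3}$. Constants hidden in $\lesssim$ may depend on $K$, while those written $C$ do not. Set $t_i=\log(T_i/T_{i+1})$. By \eqref{slow},
\begin{equation}\label{ti}
t_i\le\sigma_0,\qquad t_iT_i\le2a_i,\qquad a_N\ge2^{-N}/N\ge n^{-0.1}.
\end{equation}

\emph{Step 1: the poles.} The disc of level zero is $B(0,1)$. Each disc $Q=B(\xi_Q,\ell_i)$ of level $i<N$ has $K^6$ children of level $i+1$. Their centers form a square grid, centered at $\xi_Q$, of mesh $10^{-3}K\ell_{i+1}$. For large $K$, the children lie in $B(\xi_Q,\ell_i/100)$ and are at distance more than $10\ell_{i+1}$ from each other. So the annuli
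\[
A_Q=\{\ell_i/8<|\xi-\xi_Q|<\ell_i\}
\]
are pairwise disjoint. Let $\xi_1,\dots,\xi_n$ be the centers of level $N$, and define on $\mathcal C$
\[
F(\xi)=\prod_{l=1}^n\Big(\sinh\frac{\xi-\xi_l}2\Big)^{-1},\qquad p=\frac{F'}F=-\frac12\sum_{l=1}^n\coth\frac{\xi-\xi_l}2.
\]
A disc of radius $r\ge\ell_N/8$ contains $\lesssim nr^{3/2}$ of the points $\xi_l$. Let $\xi,\xi'\in B(0,1)$ be at distance at least $\ell_N/8$ from these points. Summing over dyadic annuli, and treating separately the poles within $2|\xi-\xi'|$ of $\xi$, we get $|p(\xi)|\lesssim n$ and $|p(\xi)-p(\xi')|\lesssim n|\xi-\xi'|^{1/2}$. Put $p_Q=p(\xi_Q+\ell_i/2)$. Then, for some $C_K\ge1$,
\begin{equation}\label{pQ}
|p-p_Q|\le C_Kn\ell_i^{1/2}\quad\text{on }A_{Q'}\text{, for all }Q'\subseteq Q.
\end{equation}
Call $Q$ \emph{active} if $1\le i<N$ and $|p_Q|\ge100C_Kn\ell_i^{1/2}$.

\emph{Step 2: the change of variables.} Fix $0\le\beta\in C_0^\infty((1/4,1/2))$ with $\int\beta(t)\,dt/t=1$. On $A_Q$, for $Q$ active of level $i$, define
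\[
\mu(\xi)=-t_i\,\beta\big(|\xi-\xi_Q|/\ell_i\big)\cos\big(2\arg(p_Q(\xi-\xi_Q))\big)\,\frac{\overline{p(\xi)}}{p(\xi)}.
\]
Put $\mu=0$ on the rest of $\mathcal C$. Note that $p^2\mu$ is real. By \eqref{pQ} and Cauchy's estimates, $|\nabla^j\mu|\lesssim t_i\ell_i^{-j}$ on $A_Q$.

Apply the measurable Riemann mapping theorem in the variable $e^\xi$, fixing $0,1,\infty$, and lift. This gives a quasiconformal diffeomorphism $Z$ of $\mathbb C$ with
\[
\dbar Z=\mu\,\partial Z,\qquad Z(0)=0,\qquad Z(\xi+2\pi i)=Z(\xi)+2\pi i.
\]
We use the following standard properties \cite[Chapters 3, 5 and 15]{aim}, valid for small $\sigma_0$. For $|\xi_0|\le1$ and $r\le1$, let $d(\xi_0,r)$ be the maximum of $|Z(\xi)-Z(\xi_0)|$ on $|\xi-\xi_0|=r$.
\begin{enumerate}
\item[(a)] By quasisymmetry, the minimum on this circle is at least $d(\xi_0,r)/C$. By H\"older continuity of $Z^{\pm1}$, $r^{1.01}/C\le d(\xi_0,r)\le C$.
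\item[(b)] For $Q$ of level $i\ge1$ put $d_Q=d(\xi_Q,\ell_i)$. The map $\zeta\mapsto(Z(\xi_Q+\ell_i\zeta)-Z(\xi_Q))/d_Q$, restricted to $1/6\le|\zeta|\le3/4$, and its inverse have uniformly bounded derivatives of each order. This follows from Schauder estimates and compactness of normalized quasiconformal maps, since a quasiconformal map has nonzero Jacobian where its coefficient is smooth.
\item[(c)] $|Z(\xi)-\xi|\le C$. This holds for $|\real\xi|\le1$ by compactness, and elsewhere by the maximum principle in the variable $e^{\mp\xi}$.
\end{enumerate}

\emph{Step 3: the frequency decreases.} We claim that, for every $Q$ of level $1\le i\le N$,
\begin{equation}\label{frequency}
|p|\,\ell_i/d_Q\lesssim nT_i^{1/2}\quad\text{on }A_Q.
\end{equation}
We use the length--area method, as in \cite{rw}. Write $\xi=\xi_Q+re^{i\vartheta}$ and $Z_0=Z(\xi_Q)$, and let $\mathcal J$ be the Jacobian of $Z$. Then $|\partial_rZ|^2=\mathcal J\mathcal D$, where
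\[
\mathcal D=\frac{|1+\mu e^{-2i\vartheta}|^2}{1-|\mu|^2}\le1+2\real(\mu e^{-2i\vartheta})+C|\mu|^2.
\]
By (a), on each ray
\[
\log\frac1{d_Q}-C\le\int_{\ell_i}^1\frac{|\partial_rZ|}{|Z-Z_0|}\,dr\le\frac12\int_{\ell_i}^1\Big(\frac{r\mathcal J}{|Z-Z_0|^2}+\frac{\mathcal D}r\Big)dr.
\]
Average over $\vartheta$. By a change of variables and (a), the first term on the right contributes at most $\frac12\log(1/d_Q)+C$. Therefore
\begin{equation}\label{lengtharea}
\log\frac{\ell_i}{d_Q}\le C+\int_{\ell_i<r<1}\Big(\frac1\pi\real\frac{\mu}{(\xi-\xi_Q)^2}+C\frac{|\mu|^2}{r^2}\Big)dA.
\end{equation}

Consider the contribution of $A_{Q'}$, where $Q'$ is an active ancestor of $Q$ of level $j<i$. If we replace $p$ by $p_{Q'}$ and $\xi_Q$ by $\xi_{Q'}$, the first term integrates to $-t_j$. These replacements change $\mu/(\xi-\xi_Q)^2$ by a factor within $1/8$ of one, since $|p/p_{Q'}-1|\le1/100$ and $|\xi_Q-\xi_{Q'}|\le\ell_j/100$. So the contribution is at most $-\frac34t_j+Ct_j^2\le-\frac58t_j$.

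The remaining contributions come from discs $Q'$ disjoint from $Q$. Group those of level $j$ according to the first level $j'\le\min(i,j)$ at which their ancestry differs from that of $Q$. Summing over the grid of level $j'$, we find that together they contribute at most
\[
Ct_j\sum_{j'\le\min(i,j)}K^{6(j-j')}\ell_j^2\,\frac{\log K}{(K\ell_{j'})^2}
\le Ct_j\,\frac{\log K}{K^2}\,K^{-2\max(j-i,0)}\le\frac{t_j}8\,2^{-\max(j-i,0)},
\]
provided $K$ is large. Let $i_*\ge0$ be the last level below $i$ at which the ancestor of $Q$ is not active. Then \eqref{lengtharea} gives
\[
\log\frac{\ell_i}{d_Q}\le C+i_*-\frac12\sum_{1\le j<i}t_j=C+i_*+\frac12\log T_i.
\]
On the other hand, \eqref{pQ} gives $|p|\lesssim n\ell_{i_*}^{1/2}\le ne^{-i_*}$ on $A_Q$; if $i_*=0$ we use $|p|\lesssim n$. This proves \eqref{frequency}.

\emph{Step 4: the potential.} Put $e^\Phi=F\circ Z^{-1}$. This function is meromorphic outside $Z(\supp\mu)$. By the chain rule,
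\[
W_0:=4\,\partial\Phi\,\dbar\Phi=-\frac{4p^2\mu}{(1-|\mu|^2)^2|\partial Z|^2}\circ Z^{-1},
\]
which is real. Let $Q$ be active of level $i$, and work on the image under $Z$ of $\{\ell_i/6<|\xi-\xi_Q|<3\ell_i/4\}$. Put $\Lambda=|p_Q|\ell_i/d_Q$. Then $\Lambda\lesssim nT_i^{1/2}$ and $\Lambda d_Q\ge n\ell_i^{3/2}\ge1$. By (b) and \eqref{ti},
\[
|\partial\Phi|-|\dbar\Phi|\gtrsim\Lambda,\qquad|\nabla^{j+1}\Phi|\lesssim\Lambda d_Q^{-j},\qquad|W_0|+d_Q|\nabla W_0|\lesssim t_i\Lambda^2\lesssim n^2a_i.
\]
By (a), $1/d_Q\lesssim\min(M^{2i},n^{0.68})$. Apply Lemma \ref{correction} with $\mathcal E=\Delta\Phi$ and $\sigma=\Lambda/d_Q\lesssim n^{1.68}\le n^2a_N$. We obtain an exact solution with potential $W_0+W_1$, equal to $\real e^\Phi$ outside $Z(\supp\mu)$. Here $n^{-2}W_0$ is as in (i) with index $i$. Since $n\le M^{2N}$, $n^{-2}W_1$ is as in (i) with index $N$.

Now let $Q$ have level $N$, and translate $Z(\xi_Q)$ to zero. On $Z(Q)$ we have $e^\Phi=e^G/z$ with $G$ holomorphic. On the image of the circle $|\xi-\xi_Q|=\ell_N/2$, (a), (b) and \eqref{frequency} give
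\[
|G'|\lesssim nT_N^{1/2}+n^{0.68}\lesssim n(Na_N)^{1/2}\le n.
\]
By the maximum principle the same bound holds inside this curve, in particular on $|z|<n^{-0.7}$. Lemma \ref{pole}, with $\alpha=na_N^{1/2}$, removes the pole. Its potential, divided by $n^2$, is as in (i) with index $N$.

These modifications take place on disjoint sets. Elsewhere we take $v=\real e^\Phi$ and $W=0$. Property (ii) follows from (c) and the formula for $F$.
\end{proof}

\section{Proof of Theorem \ref{lower}}\label{s:lower}

Fix a smooth radial function $V_0$ with $0\le V_0\le E$, $V_0=E$ for $r\le3$, and $V_0=0$ for $r\ge4$. We add to it a sequence of potentials supported in thin concentric annuli. The next lemma supplies one of them. We assume throughout that $\int_0^1\omega(t)\,dt/t=\infty$, so that $\kappa(h)\to\infty$ as $h\to0$.

\begin{lemma}\label{step}
There are $c,C>0$, depending only on $\omega$, with the following property. Let $1\le r_1<r_2\le2$, and let $V'$ be smooth, real, and equal to $V_0$ for $r\ge r_1$. Then there are arbitrarily small $h$ for which one can find
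\begin{enumerate}
\item[(i)] a real $W'\in C_0^\infty(\{r_1<r<r_2\})$ with $|W'(x)-W'(y)|\le C\omega(|x-y|)$,
\item[(ii)] an integer $k\ge c\kappa(h)/h$,
\item[(iii)] a solution of $(-h^2\Delta+V'+W'-E)v=0$ on $B(0,L)$, where $L=kh/2\sqrt E$,
\end{enumerate}
such that $r^{k/2}\mathcal N(r)$ is positive and nonincreasing on $[3,L)$, where $\mathcal N(r)=\|v(r\,\cdot)\|_{L^2(\mathbb S^1)}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{step}]
Put $r_*=\sqrt{r_1r_2}$ and $t=\log(r/r_*)$. The annulus is then $\{|t|<4\theta\}$ for some $\theta<1/10$. We fix a large integer $m$, depending on $\theta$, and then let $N\to\infty$ along a suitable sequence.

\emph{Step 1: the parameters.} The sequence $\omega_j=\omega(M^{-2j}/m)$ is nonincreasing and has infinite sum. Put $b_l=\omega_{2^{l+1}}$ and $s_l=\sum_{0\le l'\le l}2^{l'}b_{l'}$, so that $s_l\to\infty$. For $N=2^\lambda$ define
\[
a_i=b_l/s_\lambda,\qquad2^l\le i<2^{l+1},\quad i\le N.
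\]
Then $T_1=1$, and $T_{i+1}\ge(s_\lambda-s_l)/s_\lambda$ when $l<\lambda$. If \eqref{slow} fails, it follows that $s_\lambda<s_l+b_l/\sigma_0$ for some $l<\lambda$. If this happened for all $\lambda>\lambda_0$, induction would give
\[
s_\lambda\le s_{\lambda_0}+\sigma_0^{-1}\sum_{l<\lambda}b_l=o(s_\lambda),
\]
which is absurd. So \eqref{slow} holds for infinitely many $N=2^\lambda$. For these, put
\[
k=\frac{mn}2,\qquad h=\frac{\sqrt{s_\lambda}}{mn}.
\]
Since $s_\lambda=O(N)$, we have $h\to0$. For large $N$ we also have $h\ge M^{-8N}/m$, and hence
\[
4(kh)^2=s_\lambda\ge\frac12\sum_{2\le j<4N}\omega_j\ge\frac1{4\log M}\int_h^{M^{-4}/m}\frac{\omega(t)}t\,dt\ge\frac{\kappa(h)^2}{8\log M}.
\]
This proves (ii).

\emph{Step 2: the middle of the annulus.} Pull back the solution of Lemma \ref{cylinder} by $z=m\log(x/r_*)$. We obtain a solution of
\[
h^2\Delta v=s_\lambda|x|^{-2}W(z)\,v.
\]
Each summand of this potential is bounded by $C\omega(\ell)$ and has gradient at most $C\omega(\ell)/\ell$, where $\ell=M^{-2i}/m$. Since $\omega(\ell)\min(1,d/\ell)\le\omega(d)$ for all $d>0$, and at most two summands are nonzero at any point, the potential obeys the bound in (i).

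If $m$ is large, the potential vanishes for $|t|\ge\theta/2$. On $\pm t\ge\theta/2$ we then have $v=\real H_\pm$, where $H_\pm$ is holomorphic and
\begin{equation}\label{H}
\big|\log|H_\pm|+k|t|\big|\le k\theta/10,\qquad k/2\le|xH_\pm'/H_\pm|\le2k.
\end{equation}
Let $P'=-h^2\Delta+V'-E$, which equals $-h^2\Delta$ for $r_1\le r\le3$. We next find real solutions $v_\pm$ of $P'v_\pm=0$ on the two sides that are close to $\real H_\pm$.

\emph{Step 3: the inner solution.} Let $\chi(t)$ be a cutoff equal to zero for $t\le-4\theta$ and to one for $t\ge-3\theta$. On $t<-\theta/2$ put $g=P'(\chi\real H_-)$, and extend it by zero. It is supported in $-4\theta\le t\le-3\theta$, and $\|g\|\le e^{-2.8k\theta}$ for large $N$. As $V'$ is Lipschitz, Lemma \ref{interior} gives $\|\phi\|\le e^{C'/h}\|P'\phi\|$ for $\phi\in C_0^\infty(B(0,2))$, with $C'$ independent of $N$. By duality, there is a real $v_1$ on $B(0,2)$ with
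\[
P'v_1=g,\qquad\|v_1\|_{L^2(B(0,2))}\le e^{C'/h}\|g\|\le e^{-2.7k\theta}.
\]
The last inequality uses $kh\to\infty$. Put $v_-=\chi\real H_--v_1$ on the disc $t<-\theta/2$.

\emph{Step 4: the outer solution.} Expand $H_+=\sum_{l\ge k}c_lx^{-l}$. By \eqref{H} on $r=2$, $|c_l|\le2^l$. Let $R_l$ solve
\[
(r\partial_r)^2R_l=\big(l^2-h^{-2}r^2(E-V_0)\big)R_l,\qquad R_l(L)=0,\quad R_l'(L)<0.
\]
On $(0,L)$ the coefficient is at least $l^2/4$. So $R_l>0$ there, and $r^{-l/2}(rR_l'+lR_l/2)$ is nondecreasing, hence negative. Thus $r^{l/2}R_l$ is decreasing. For $r\le3$, $R_l$ is a combination of $r^{\pm l}$. Since $R_l(3)>0>R_l'(3)$, we can normalize it so that $R_l=r^{-l}+\gamma_l(r/9)^l$ there, with $|\gamma_l|<1$. Put
\[
v_+=\real\sum_{l\ge k}c_lR_l(r)e^{-il\arg x}.
\]
The series converges locally uniformly for $t>\theta/2$, $r<L$, and $P'v_+=0$. For $r\le3$ we have $v_+-\real H_+=O((2/3)^k)$. The norm of $v_+$ on circles is given by $\mathcal N(r)^2=\pi\sum|c_l|^2R_l(r)^2$, which has the required monotonicity.

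\emph{Step 5: gluing.} Near $\theta\le\pm t\le2\theta$, the function $v_\pm-\real H_\pm$ is harmonic. On this annulus $|H_\pm|\ge e^{-2.1k\theta}$, so each of its derivatives is $O(e^{-k\theta/2}|H_\pm|)$. Let $\chi_\pm$ pass from zero to one within $\theta<\pm t<2\theta$. Apply Lemma \ref{correction} to
\[
e^\Phi=H_\pm+\chi_\pm(v_\pm-\real H_\pm),\qquad W_0=0,\quad\Lambda=k,\quad\sigma=e^{-k\theta/4}.
\]
This joins $v$ to $v_\pm$. The additional potentials tend to zero in $C^1$ as $N\to\infty$, so they too obey the bound in (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Put $r_1=1$. At stage $j\ge1$, choose $r_{j+1}\in(r_j,r_j+2^{-j})$ and apply Lemma \ref{step} to $V'=V_{j-1}$ and the annulus $r_j<r<r_{j+1}$. We obtain $h_j<1/j$ and $V_j=V_{j-1}+W_j$. The $W_j$ are uniformly bounded and have disjoint supports. So $V=V_0+\sum W_j$ has compact support and modulus $\omega$.

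Let $k,L,v,\mathcal N$ be the data of stage $j$, with $h_j$ so small that $L>300$, and let $P_j=-h_j^2\Delta+V_j-E$. Let $\chi$ be a cutoff with bounded derivatives, equal to one on $B(0,L/4)$ and supported in $B(0,L/2)$. Then $f=P_j(\chi v)$ is supported in $L/4\le r\le L/2$. Caccioppoli's inequality and the monotonicity of $r^{k/2}\mathcal N$ give
\begin{equation}\label{quasi}
\|f\|\le CL\,\mathcal N(L/8),\qquad\|v\|_{L^2(R<r<2R)}\ge\Big(\frac L{16R}\Big)^{k/2}\mathcal N(L/8),\qquad3\le R\le\frac L{100}.
\end{equation}
By Rellich's theorem and unique continuation, $P_j$ has no kernel in $L^2$. The spectral theorem then shows that
\[
(P_j-i\varepsilon)^{-1}f=\chi v+i\varepsilon(P_j-i\varepsilon)^{-1}\chi v\to\chi v\quad\text{in }L^2\text{ as }\varepsilon\to0.
\]
Fix $\varepsilon_j>0$ so that the difference has norm at most $\mathcal N(L/8)/4$.

With $P=-h_j^2\Delta+V-E$, the resolvent identity gives
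\[
\|(P-i\varepsilon_j)^{-1}f-(P_j-i\varepsilon_j)^{-1}f\|\le\varepsilon_j^{-1}\|V-V_j\|_{L^2}\,\|(P_j-i\varepsilon_j)^{-1}f\|_{L^\infty}.
\]
The last factor is finite because $H^2\subset L^\infty$. Moreover $\|W_i\|_{L^2}\le C(r_{i+1}-r_i)^{1/2}$. At stage $i$ we choose $r_{i+1}-r_i$ so small that, for each $j<i$, the contribution of $W_i$ to the right side is at most $2^{-i}\mathcal N(L/8)/4$. Then, for every $j$,
\[
\|(P-i\varepsilon_j)^{-1}f-\chi v\|\le\mathcal N(L/8)/2.
\]

Together with \eqref{quasi}, this shows that for $3\le R\le L/100$ and large $j$ the norm in \eqref{bound3} is at least
\[
cL^{-1-2s}\Big(\frac L{16R}\Big)^{k/2}\ge\Big(\frac L{16R}\Big)^{k/4}.
\]
Since $k\ge c\kappa/h_j$ and $L\ge c\kappa$, we obtain \eqref{bound3} after decreasing $c$ and discarding finitely many $j$.
\end{proof}

\end{document}
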